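\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tw}{Tw}

\title{Mutation classes of linking graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the closure of a non-split positive braid is determined, up to positive Conway mutation, by the mutation class of its linking graph, considered as an abstract quiver. As an application, we show that real morsifications with mutation equivalent quivers come from topologically equivalent plane curve singularities. This is one of the two implications in the main conjecture of Fomin, Pylyavskyy, Shustin and Thurston.
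\end{abstract}

\maketitle

\section{Introduction}

Positive braids connect knot theory with plane curve singularities and with cluster algebras. In all three subjects, a positive braid word $\beta$ is studied through the same directed graph $\Gamma(\beta)$. Its vertices are the Hopf bands that make up the fibre surface of the closure $\widehat\beta$, and its arrows record their intersections. Baader, Lewark and Liechti call $\Gamma(\beta)$ the linking graph. They prove that for a prime braid it determines the oriented link $\widehat\beta$, provided that one remembers its embedding in the plane~\cite[Theorem~1]{BLL}.

In cluster theory, the embedding is forgotten, and $\Gamma(\beta)$ is a quiver considered up to \emph{mutation}. Mutation at a vertex $k$ adds an arrow $i\to j$ for every path $i\to k\to j$, reverses the arrows at $k$, and cancels oriented 2-cycles. A typical sequence of mutations leads through non-planar quivers with multiple arrows, which have no evident relation to any braid. We show that the link can nevertheless be recovered from the mutation class, up to one unavoidable ambiguity.

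A \emph{Conway sphere} is a sphere that meets a link transversely in four points. It is \emph{essential} if it is incompressible in the link exterior. A Conway mutation rotates a ball bounded by such a sphere through $180^\circ$, exchanging the four points in pairs. It is \emph{positive} if it respects the orientations of the strands at these points. Two oriented links are \emph{positive mutants} if they are related by a finite sequence of such operations. A positive braid word is \emph{non-split} if every generator occurs in it.

\begin{theorem}\label{thm:braid}
Let $\beta$ and $\beta'$ be non-split positive braid words whose linking graphs are mutation equivalent as abstract quivers. Then $\widehat\beta$ and $\widehat{\beta'}$ are positive mutants. If moreover $\widehat\beta$ is prime and has no essential Conway sphere, then they are isotopic as oriented links.
\end{theorem}

The first conclusion cannot be improved to an isotopy. The distinct knots $13n_{241}$ and $-13n_{300}$ are closures of positive braids whose linking graphs are two orientations of one tree~\cite[Section~6]{BLL}, and all orientations of a tree are mutation equivalent. The second conclusion applies to all algebraic links (Lemma~\ref{lem:algebraic}) and to all positive braid L-space knots~\cite{Kr,LMZ}. In every case, the mutation class determines the double branched cover and the HOMFLY polynomial. For positive braids, the latter confirms a conjecture of Galashin and Lam~\cite[Conjecture~9.2]{GL}. The strongest earlier result in this direction is due to Casals, who recovers the torsion part of the Alexander module from the mutation class~\cite{Ca}.

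A real morsification of a plane curve singularity also gives rise to a quiver. Fomin, Pylyavskyy, Shustin and Thurston conjecture that two such quivers are mutation equivalent if and only if the singularities have the same complex topological type~\cite[Conjecture~5.5]{FPST}. We prove the implication from quivers to topology, with no further hypothesis.

\begin{theorem}\label{thm:sing}
If two real morsifications of isolated plane curve singularities have mutation equivalent quivers, then the singularities have the same complex topological type.
\end{theorem}

This was known for isomorphic quivers~\cite{BK,LS,FPST}, for mutations induced by moves of plabic graphs, and for simple singularities~\cite{FPST}. Casals proved it when both divides are malleable and the topological type is determined by the integral monodromy module, as it is for irreducible singularities~\cite{Ca}. We do not prove the converse of either theorem.

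Our method is to apply the mutations to the core curves of the Hopf bands, on a fixed surface. This operation was introduced by Shende, Treumann and Williams~\cite{STW}. Casals and Gao showed that for positive braids, it never creates crossings that are invisible in the quiver~\cite{CG}. We reprove their result in a form that is invariant under Hurwitz moves, which makes it available for all morsifications. The main new step is to determine the links of all the curve systems that can arise in this way with a given linking graph as their quiver.

The next section associates a link with a system of curves. Section~\ref{sec:mutation} shows that mutation preserves this link, and Section~\ref{sec:rigid} controls the crossings of the mutated curves. The realisations of a linking graph are analysed in Section~\ref{sec:real}. The two theorems are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}. We end with some open problems.

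\section{Linking graphs and curve systems}\label{sec:defs}

\subsection{Linking graphs}
We draw a positive braid word from top to bottom, with a horizontal bar in column $i$ for each letter $\sigma_i$. A \emph{brick} is the interval between two consecutive bars of a column. The bricks are the vertices of $\Gamma(\beta)$. A \emph{vertical} arrow leads from each brick to the one just below it. Two bricks in adjacent columns are joined by a \emph{slanted} arrow, from the lower to the higher one, if their intervals overlap and neither contains the other.

If a brick $w$ has two neighbours in an adjacent column, $u$ and the higher one $u'$, then $u\to w\to u'\to\cdots\to u$ is a chordless oriented cycle. We call it a \emph{face} with \emph{apex} $w$. The faces are the boundaries of the bounded regions of $\Gamma(\beta)$.

In a quiver with numbered vertices, an arrow $i\to j$ is \emph{decreasing} if $i>j$. We number the bricks column by column from left to right, and from top to bottom in each column. Then every face has exactly one decreasing arrow.

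\subsection{Curve systems}
Surfaces are compact, connected and oriented, with non-empty boundary. We write $\tau_\gamma$ for the right-handed Dehn twist along $\gamma$, and compose maps from right to left. In homology, $\tau_\gamma(x)=x+(\gamma\cdot x)\gamma$.

\begin{definition}
A \emph{curve system} $C=(\gamma_1,\dots,\gamma_n)$ on a surface $\Sigma$ is a sequence of oriented simple closed curves in general position whose classes form a basis of $H_1(\Sigma;\Z)$. Its quiver $Q(C)$ has $\max(\gamma_i\cdot\gamma_j,0)$ arrows $i\to j$. The system is \emph{coherent} if, for all $i\ne j$, all crossings of $\gamma_i$ with $\gamma_j$ have the same sign.
\end{definition}

In a coherent system, we identify crossings with arrows. A \emph{polygon} is an immersed disc with convex corners at crossings and sides on the curves, such that the orientations of the sides fit together. Its corners, read anticlockwise, form an oriented cycle in $Q(C)$. A polygon is \emph{empty} if it is a complementary region of the curves.

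Let $\Gamma$ be a connected plane quiver whose bounded regions have oriented boundaries. The construction in~\cite[Section~4]{BLL} produces a coherent system with quiver $\Gamma$, which we call the \emph{standard system}. The crossings on each curve occur in the cyclic order given by the embedding. The complementary discs are empty polygons, one for each bounded region of $\Gamma$. No two of them share a side, so there are no other polygons.

If $\Gamma(\beta)$ is connected, its standard system $C(\beta)$ consists of the brick curves on the fibre surface $\Sigma_\beta$ of $\widehat\beta$, and the monodromy is $\tau_{\gamma_1}\cdots\tau_{\gamma_n}$~\cite[Section~5]{BLL}. Here the braid is directed so that arrows are positive crossings. The order of the factors can be checked on the triangle $\Gamma(\sigma_1\sigma_2\sigma_1\sigma_2\sigma_1)$. Our order gives trace $1$ on homology, as it must for the torus link $T(2,4)$, while the opposite order gives $-1$.

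\subsection{The link of a curve system}
Let $U\Sigma$ be the circle bundle of oriented tangent directions of $\Sigma$. The curves of a system $C$ lift to disjoint knots in $U\Sigma$, by means of their tangent directions. We perform a surgery on each of these knots, following the idea of~\cite{STW}.

Near a curve $\gamma=\{r=0\}$, choose coordinates $(s,r)\in\R/\Z\times[-1,1]$ such that $\partial_s$ points along $\gamma$ and $\partial_r$ to its left. Let $\theta$ be the anticlockwise angle from $\partial_s$. Let $g\colon\R\to\R$ satisfy $g(\theta+2\pi)=g(\theta)+1$, rise from $0$ to $1$ in a small neighbourhood of $0$, and be locally constant away from $2\pi\Z$. Cut along $r=0$ and reglue by
\begin{equation}\label{eq:glue}
(s,\theta,0^-)\sim(s+g(\theta),\theta,0^+).
\end{equation}
This is a Dehn surgery on the lift of $\gamma$. Its coefficient differs by one from the framing $\partial_\theta$, with a sign that does not depend on any choices.

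Now fill each torus over $\partial\Sigma$ with a solid torus whose meridians are the fibres. The cores of these solid tori, oriented like $\partial\Sigma$, form a link $L(C)$ in a closed oriented 3-manifold. It depends only on the isotopy class of the framed link of lifts.

For later use, fix a monotone function $\chi\colon[0,1]\to[0,1]$ that equals $1$ near $0$ and $0$ near $1$. Then $\tau_\gamma$ is the map $(s,r)\mapsto(s-\chi(r),r)$ for $r>0$, and the identity elsewhere.

\subsection{Layered systems}
Let $C$ be coherent. Since the curves form a basis, $T\Sigma$ has a trivialisation, unique up to homotopy, in which all of them have winding number zero. Their tangent directions then lift to angle functions $\theta_i\colon\gamma_i\to\R$. The \emph{weight} of an arrow $x\colon i\to j$ is the integer $w(x)$ such that
\[
\theta_j(x)-\theta_i(x)+2\pi w(x)\in(0,\pi).
\]
Other choices of the lifts change $w$ by a coboundary. Let $w_0$ be $1$ on decreasing arrows and $0$ on all others. We call $C$ \emph{layered} if $w-w_0$ is a coboundary. Equivalently, the lifts can be chosen so that $0<\theta_j-\theta_i<2\pi$ at all crossings with $i<j$. For a layered system we always make this choice.

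\begin{lemma}\label{lem:layered}
Let $C$ be a coherent system.
\begin{enumerate}
\item The corners of any polygon have total weight $1$. Hence $C$ is layered if the cycle space of $Q(C)$ is spanned by polygons with exactly one decreasing arrow each.
\item If $C$ is layered, then $L(C)$ is the binding of the open book $(\Sigma,\tau_{\gamma_1}\cdots\tau_{\gamma_n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Travel anticlockwise round a polygon. The direction of travel turns through $2\pi$ in total. At a corner $x\colon i\to j$ it turns through $\theta_j-\theta_i+2\pi w(x)$, and along a side it changes by the change of the angle function. The terms involving angle functions cancel, which proves (1).

For (2), write $U\Sigma=\Sigma\times\R/2\pi\Z$ and choose constants $0<c_1<\dots<c_n<2\pi$. Linear interpolation between $\theta_i$ and $c_i$ preserves the inequalities $0<\theta_j-\theta_i<2\pi$. It therefore moves the framed lifts, disjointly, into the pages at heights $c_i$. In a thin layer around such a page, the map $s\mapsto s-\chi(r)g(\theta)$ for $r>0$ undoes the regluing~\eqref{eq:glue}. This map is the identity at the bottom of the layer and $\tau_\gamma$ at the top. So the flow of $-\partial_\theta$ has return map $\tau_{\gamma_1}\cdots\tau_{\gamma_n}$.
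\end{proof}

In particular, $C(\beta)$ is layered and $L(C(\beta))=\widehat\beta$.

\section{Mutation of curve systems}\label{sec:mutation}

The \emph{mutation} $\mu_kC$ is obtained from $C$ by reversing $\gamma_k$ and replacing $\gamma_j$ by $\tau_{\gamma_k}(\gamma_j)$ whenever $\gamma_k\cdot\gamma_j>0$. The formula for a twist in homology shows that $\mu_kC$ is a curve system, and that its quiver is the mutation of $Q(C)$ at $k$. We call $C$ \emph{totally coherent} if every system obtained from it by iterated mutation can be made coherent by isotoping the individual curves.

\begin{proposition}\label{prop:link}
Let $C$ be coherent, and suppose that the curves of $\mu_kC$ can be isotoped to form a coherent system. Then there is such a system $C'$ with $L(C')=L(C)$.
\end{proposition}

\begin{proof}
Use the coordinates $(s,r,\theta)$ near $\gamma_k$, and let the other curves cross this annulus in segments on which $s$ is constant. The lift of $\gamma_j$ lies at $\theta=\pi/2$ if $\gamma_k\cdot\gamma_j>0$, and at $\theta=-\pi/2$ if $\gamma_k\cdot\gamma_j<0$. The surgery for the reversed curve $-\gamma_k$ is given by~\eqref{eq:glue} with $g(\theta-\pi)$ in place of $g(\theta)$.

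The function $h(\theta)=g(\theta)-g(\theta-\pi)$ is periodic. It equals $1$ near $\pi/2$ and $0$ near $-\pi/2$. The map
\[
(s,\theta,r)\mapsto(s-\chi(r)h(\theta),\theta,r)\qquad(r>0),
\]
extended by the identity, is a diffeomorphism from the first reglued manifold to the second. It fixes the lifts at $\theta=-\pi/2$. It applies $\tau_{\gamma_k}$ to the lifts at $\theta=\pi/2$, preserving their framing. The twisted arcs are disjoint in $\Sigma$ and have tangent angles in $(0,\pi)$, so a vertical isotopy turns their images into their tangent lifts. Thus $L(\mu_kC)=L(C)$.

It remains to remove the superfluous crossings. We claim that in the universal cover of $\Sigma$, \emph{any two lifted curves of $\mu_kC$ pass through their common points in opposite orders}. Lifts of two curves in minimal position meet at most once. So the only case to consider is that of a twisted curve and a curve $\gamma_l$ with $\gamma_k\cdot\gamma_l<0$. The lifts of the annulus around $\gamma_k$ cut the universal cover into strips and complementary pieces, whose adjacency graph is a tree. Orient this tree by increasing $r$. A lift of the twisted curve follows a directed path in the tree, and a lift of $\gamma_l$ follows a directed path backwards. In each strip or piece, they meet at most once. This proves the claim.

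Any system of simple closed curves can be brought into pairwise minimal position by ambient isotopies, triangle moves and removals of empty bigons~\cite{GS}. These moves preserve the claimed property. Hence each bigon is removed through a tangency at which the two curves point in opposite directions. The tangent lifts therefore stay disjoint throughout, and the link does not change. By hypothesis, the resulting system is coherent.
\end{proof}

\begin{lemma}\label{lem:polygon}
Let $C$ be coherent and totally coherent, and let $1\to2\to\cdots\to m\to1$ be a chordless cycle of simple arrows in $Q(C)$. Then exactly one complementary region of $\gamma_1\cup\dots\cup\gamma_m$ is a polygon with these $m$ corners.
\end{lemma}

\begin{proof}
Mutate successively at $1,\dots,m-2$. This leaves $\gamma_m$ unchanged. It replaces $\gamma_{m-1}$ by the curve $\delta$ obtained from $\gamma_1\cup\dots\cup\gamma_{m-1}$ by resolving all crossings according to the orientations. Now $\delta$ meets $\gamma_m$ in two points of opposite signs. By total coherence and the bigon criterion~\cite{FM}, some complementary region of $\delta\cup\gamma_m$ is a bigon.

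Both arcs of $\delta\setminus\gamma_m$ pass through every resolved crossing, and only one of them bounds the bigon. So at these crossings the bigon does not lie between the two strands. When the crossings are restored, it becomes a disc with $m$ convex corners. The signs of the crossings show that its sides are consistently oriented.

The only other possible polygon uses the complementary arc of each curve. If both existed, $\gamma_1+\dots+\gamma_m$ would be null-homologous.
\end{proof}

\section{Rigid systems}\label{sec:rigid}

This section gives a criterion for total coherence. It is modelled on the rigidity of quivers with potential~\cite{DWZ}, which Casals and Gao used for the same purpose~\cite{CG}. We formulate it through Hochschild homology, so that it is unaffected by Hurwitz moves.

\subsection{Directed categories}
Let $\K$ be an algebraically closed field of characteristic two. The curves of a system $C$ are exact for a suitable exact symplectic structure on $\Sigma$, and they are graded by their angle functions. The resulting Fukaya category does not depend on the choice of this structure. We use the following standard facts about it~\cite{Se1,Se2}.

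\begin{itemize}
\item[(F1)] We have $HF^*(\gamma,\gamma)=H^*(S^1;\K)$. For non-isotopic curves in minimal position, the crossings form a basis of $HF^*(\gamma_i,\gamma_j)$, and a crossing has degree $\lfloor(\theta_j-\theta_i)/\pi\rfloor+1$. Products among distinct curves count immersed discs with convex corners.
\item[(F2)] The curve $\tau_\gamma(\delta)$ is isomorphic to the cone of the evaluation map $HF^*(\gamma,\delta)\otimes\gamma\to\delta$.
\item[(F3)] The diagonal bimodule is quasi-isomorphic to its dual, shifted by $[-1]$.
\item[(F4)] Let $\cA(C)$ be the directed $A_\infty$-category of $C$, which retains only the identities and the morphisms from $\gamma_i$ to $\gamma_j$ with $i<j$. A \emph{Hurwitz move} replaces $(\gamma_i,\gamma_{i+1})$ by $(\tau_{\gamma_i}(\gamma_{i+1}),\gamma_i)$, or is the inverse of this. It changes $\cA(C)$ by a mutation of exceptional collections in the category $\Tw\cA(C)$ of twisted complexes. In particular, the new directed category depends only on the old one, and has an equivalent category of twisted complexes.
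\end{itemize}

Let $\cB(C)=\cA(C)\oplus\cA(C)^\vee[-3]$ be the trivial extension of $\cA(C)$ by its shifted dual bimodule. In $\Tw\cB(C)$ we have the duality
\[
\Hom^p(X,Y)\cong\Hom^{3-p}(Y,X)^\vee .
\]

\begin{definition}
A system $C$ of $n$ curves is \emph{rigid} if $\dim HH_0(\cB(C))=n$.
\end{definition}

The inclusion $\cA(C)\subset\Tw\cA(C)$ induces a full embedding of trivial extensions, whose image generates. By the Morita invariance of Hochschild homology, rigidity depends only on $\Tw\cA(C)$. It is therefore independent of the gradings and invariant under Hurwitz moves.

\subsection{Traces}
Call objects $Y_1,\dots,Y_n$ of $\Tw\cB(C)$ a \emph{simple collection} if they generate, if $\Hom^*(Y_i,Y_i)=\K\oplus\K[-3]$, and if $\Hom^*(Y_i,Y_j)$ lies in degrees $1$ and $2$ for $i\neq j$. The quiver of the collection has one arrow $i\to j$ for each basis element of $\Hom^1(Y_i,Y_j)$.

Choose a strictly unital minimal model on these objects, with products $\mathfrak m_d$. Each basis element $y$ of $\Hom^2(Y_i,Y_j)$ gives a \emph{relation}. This is the sum of all paths from $i$ to $j$, each multiplied by the coefficient of $y$ in the product $\mathfrak m_d$ of its arrows. A \emph{trace} is a linear form on the path algebra that vanishes on all but finitely many paths, on commutators, and on the ideal of relations.

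\begin{lemma}\label{lem:trace}
For any simple collection, $C$ is rigid if and only if every trace vanishes on all paths of positive length. In that case, each $\Hom^*(Y_i,Y_j)$ with $i\ne j$ is concentrated in a single degree.
\end{lemma}

\begin{proof}
By Morita invariance, we may compute $HH_0$ from the normalised Hochschild complex of the minimal model. A chain $a_0[a_1|\cdots|a_d]$ has cohomological degree $\deg a_0+\sum_{p\geq1}(\deg a_p-1)\geq0$. So $HH_0$ is the space of cycles of degree zero. These are combinations of chains $e[a_1|\cdots|a_d]$, where $e$ is an identity and the $a_p$ have degree one. The differential of such a chain is
\[
a_1[a_2|\cdots|a_d]+a_d[a_1|\cdots|a_{d-1}]
+\sum e[a_1|\cdots|\mathfrak m_q(a_p,\dots,a_{p+q-1})|\cdots|a_d].
\]
View a combination of these chains as a linear form on paths. The first two terms cancel precisely if the form is invariant under cyclic rotation. The last sum vanishes precisely if the form kills the ideal of relations. So $HH_0$ is the space of traces, and the trivial paths contribute $n$ dimensions to it.

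Relations consist of paths of length at least two between distinct vertices. Closed paths occurring in the ideal thus have length at least three, and a 2-cycle in the quiver would define a trace. Hence a rigid system admits no 2-cycles. Duality gives the last statement.
\end{proof}

Suppose that $C$ is layered. By (F1), morphisms between distinct objects of $\cA(C)$ have degree $1$ for increasing arrows and degree $2$ for decreasing ones. So the $\gamma_i$ form a simple collection in $\cB(C)$, with quiver $Q(C)$. For degree reasons, the only non-trivial products in $\cA(C)$ have all inputs in degree one. They count polygons, each of which has exactly one decreasing arrow by Lemma~\ref{lem:layered}.

The products in the dual bimodule are the cyclic rotations of these. The relations are therefore the cyclic derivatives $\partial_aW$, where $W$ is the sum of all polygons. Explicitly, $\partial_aW$ is the sum of the paths that complete the arrow $a$ to a polygon.

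The next lemma is a version of results in~\cite{BIRS,CG}.

\begin{lemma}\label{lem:braidrigid}
If $\Gamma(\beta)$ is connected, then $C(\beta)$ is rigid.
\end{lemma}

\begin{proof}
Here $W$ is the sum of the faces. We show that the traces of $\Gamma(\beta)$ with the relations $\partial_aW$ vanish in positive length. We do so for all positive words, by induction on their length. Let $\sigma_i$ be the first letter. If column $i$ has no brick, deleting this letter changes nothing. Otherwise, let $v$ be the top brick of column $i$.

We claim that every path that starts at $v$ and leaves column $i$ lies in the ideal of relations. It suffices to treat a path $v\to\cdots\to u\to w$ whose only slanted arrow is the last one, and we use induction on its length. The top bar of $w$ lies above $u$ and below the first bar of the word. So it lies beside a brick $x$ of column $i$ above $u$, and there is an arrow $b\colon w\to x$. This arrow belongs to a face with apex $w$, and to at most one other face, with apex $x$. The relation $\partial_bW$ thus equates $x\to\cdots\to u\to w$ either with zero or with a path that leaves column $i$ at $x$. The claim follows.

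A trace consequently vanishes on all closed paths through $v$. It then restricts to a trace of $\Gamma(\beta)\setminus v$, which is the linking graph of the word with its first letter deleted.
\end{proof}

\subsection{Rigidity implies total coherence}
For a quiver $Q$, let $V_{ij}$ be the vector space spanned by the arrows $i\to j$. The group $G=\prod GL(V_{ij})$ acts on the space $U$ spanned by the oriented 3-cycles, taken up to rotation. For a coherent system $C$ with quiver $Q$, let $W_3(C)\in U$ be the sum of its triangular polygons.

\begin{proposition}\label{prop:coherent}
A rigid layered system $C$ is totally coherent. If $C'$ is a coherent system obtained from $C$ by iterated mutation and isotopy, then the $G$-orbit of $W_3(C')$ is dense in $U$.
\end{proposition}

\begin{proof}
We deform $\cB=\cB(C)$ to the Fukaya category, using an idea of Seidel~\cite{Se3}. Let $\cF$ be a strictly unital minimal model of the Fukaya category on the curves of $C$, and let $\cA\subset\cF$ be its directed subcategory. Take a variable $\hbar$ of degree $2$ and set
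\[
\cR=\cA\oplus\hbar\cF\oplus\hbar^2\cF\oplus\cdots\subset\cF\otimes\K[\hbar].
\]
This is an $A_\infty$-category whose morphism spaces are finitely generated free $\K[\hbar]$-modules. Setting $\hbar=1$ gives $\cF$, with its grading forgotten. Setting $\hbar=0$ gives the trivial extension $\cA\oplus(\cF/\cA)[-2]$.

By (F3), there is a bimodule map $\cF\to\cA^\vee[-1]$. Its restriction to $\cA$ is null-homotopic, because the Hochschild homology of a directed category is concentrated in degree zero. The induced map $\cF/\cA\to\cA^\vee[-1]$ is a quasi-isomorphism, by Poincar\'e duality. So the specialisation of $\cR$ at $\hbar=0$ is $\cB$.

For every iterated mutation $(\gamma'_1,\dots,\gamma'_n)$ of $C$, we construct twisted complexes $X_1,\dots,X_n$ over $\cR$ with three properties.
\begin{enumerate}
\item At $\hbar=0$, they specialise to a simple collection $Y_1,\dots,Y_n$.
\item At $\hbar=1$, they specialise to $\gamma'_1,\dots,\gamma'_n$.
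\item $\dim\Hom^1(Y_i,Y_j)-\dim\Hom^2(Y_i,Y_j)=\gamma'_i\cdot\gamma'_j$.
\end{enumerate}
For $C$ itself, take the objects of $\cR$.

Suppose that the $X_i$ are given, and let $i\ne j$. By Lemma~\ref{lem:trace}, $\Hom^*(Y_i,Y_j)$ lies in a single degree. A torsion summand of the graded $\K[\hbar]$-module $\Hom^*(X_i,X_j)$ would contribute to $\Hom^*(Y_i,Y_j)$ in two degrees of different parity. So this module is free, with generators in one degree, which is $1$ or $2$. Its rank is $|\gamma'_i\cdot\gamma'_j|$ by (3). Setting $\hbar=1$ and using (F1), we find that $|\gamma'_i\cdot\gamma'_j|$ is the geometric intersection number. Thus the system is coherent once it is in minimal position.

To mutate at $k$, replace $X_k$ by $X_k[-1]$. For each $j$ with $b=\gamma'_k\cdot\gamma'_j>0$, replace $X_j$ by the cone of the map $X_k[-1]^{\oplus b}\to X_j$ given by a free basis. In both specialisations, this is the cone of the evaluation map. So (2) follows from (F2). Property (3) persists because the classes in the Grothendieck group change in the same way as the homology classes.

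We check (1), which is the usual tilting argument~\cite{KY}. The new objects $Y'_i$ still generate. The twist along the spherical object $Y_k$ is an autoequivalence taking $Y_k$ to $Y_k[-2]$. So endomorphisms, and morphisms between two twisted objects, are unchanged. Let $j$ be a twisted index and $l\neq k$ an untwisted one. Then $\Hom^*(Y'_k,Y'_j)$ lies in degree $2$, and $\Hom^*(Y'_k,Y_l)$ in degree $1$. The exact triangle $Y_j\to Y'_j\to Y_k^{\oplus b}$ shows that $\Hom^*(Y'_j,Y_l)$ lies in degrees $1$ and $2$. The remaining cases follow by duality. This completes the induction, and proves total coherence.

For the last statement, note that $\Hom^*(X_i,X_j)$ contains no multiples of $\hbar$ in degrees $1$ and $2$ when $i\neq j$. So products of two classes of degree one are the same at $\hbar=0$ and at $\hbar=1$, where they count triangles. The quadratic parts of the relations of the $Y_i$ are therefore the elements $\partial_aW_3(C')$.

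The image of the Lie algebra of $G$ in $U$ is spanned by the cycles $a'\,\partial_aW_3(C')$, with $a'$ parallel to $a$. A linear form on $U$ that kills them defines a trace supported in length three, and so it is zero. The orbit map has surjective differential, and the orbit is dense.
\end{proof}

\section{Realisations of a linking graph}\label{sec:real}

Throughout this section, $\Gamma(\beta)$ is connected, and $C$ is a coherent, totally coherent system with quiver $\Gamma(\beta)$ on some surface $\Sigma$. We number its curves like the bricks. Our goal is the following.

\begin{proposition}\label{prop:real}
The link $L(C)$ is a positive mutant of $\widehat\beta$.
\end{proposition}

\subsection{Variants of the fibre surface}
Columns without bricks can be removed by destabilisation. Let the remaining columns be $1,\dots,N$, and let column $i$ have $r_i$ bars. This column gives a fibre surface $S_i$ of the torus link $T(2,r_i)$, made of a left and a right Seifert disc joined by $r_i$ bands. Its monodromy $\varphi_i$ is the product of the twists of column $i$. The hyperelliptic involution $\iota_i$ exchanges the two discs, reverses each brick curve, and commutes with $\varphi_i$. The bands divide the boundary of each disc into $r_i$ arcs, which we call \emph{gaps}.

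The surface $\Sigma_\beta$ is the Murasugi sum of the $S_i$. The summands $S_i$ and $S_{i+1}$ are glued along a $2k_i$-gon, which we call a \emph{patch}. In $S_i$, this patch lies in the right disc, and has one side in each gap that faces a bar of column $i+1$. In $S_{i+1}$, it lies in the left disc in the same way. Connectedness of $\Gamma(\beta)$ means that $k_i\geq2$.

A \emph{variant} of $\Sigma_\beta$ is an abstract open book with monodromy $\varphi_1\cdots\varphi_N$, obtained by changing the gluings in the following ways.
\begin{itemize}
\item A patch of $S_i$ may be replaced by its image under $\iota_i$, and may be isotoped within its Seifert disc. The gluing map is carried along. The two patches on each $S_i$ must end up disjoint.
\item If $k_i=2$, the gluing map may be composed with the half-turn of the rectangle.
\end{itemize}

\begin{lemma}\label{lem:variant}
The binding of any variant is a link in $S^3$ that is a positive mutant of $\widehat\beta$.
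\end{lemma}

\begin{proof}
The monodromy of a Murasugi sum is the product of the monodromies of the summands~\cite{Ga,Sta}. So a variant is realised by an iterated Murasugi sum in $S^3$.

Suppose that the two patches of $S_i$ lie in the same Seifert disc. They are then separated by an arc joining two gaps. Draw the closed 2-braid along the equator of a 2-sphere, with the Seifert discs as polar caps. The half-turn of $S^3$ about the equator preserves $S_i$ and induces $\iota_i$.

We may assume that the separating arc and its image under $\iota_i$ lie on two meridians of the sphere. These meridians cut out a lune, which extends to a ball that is invariant under the half-turn. The ball contains exactly one of the patches, and its boundary meets $S_i$ in the two arcs. Place the summand attached at each patch in a small neighbourhood of that patch. The boundary of the ball is now a Conway sphere. Rotating the ball is a positive mutation, and it moves one patch into the other disc by $\iota_i$.

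After such mutations, the patches of each $S_i$ lie in different discs. After reparametrising $S_i$ by $\iota_i$ if necessary, they are in their original positions.

Finally, the two ways of plumbing along a rectangle differ by a positive mutation, namely the half-turn of a ball containing one summand about the axis normal to the rectangle~\cite[Section~6]{BLL}.
\end{proof}

\subsection{Two adjacent columns}

\begin{lemma}\label{lem:two}
For each $i<N$, there is an orientation-preserving embedding into $\Sigma$ of the sum of $S_i$ and $S_{i+1}$, glued as in $\Sigma_\beta$ or, if $k_i=2$, possibly with a half-turn. It takes each brick curve to the corresponding curve of $C$, up to isotopy and orientation.
\end{lemma}

\begin{proof}
Discard the curves of all other columns. The slanted arrows between the two columns form a path $z_1\leftarrow z_2\leftarrow\cdots\leftarrow z_m$, where $m\geq2$ and $k_i=\lfloor m/2\rfloor+1$. For $1<t<m$, let $F_t$ be the face with apex $z_t$. It consists of $z_t$ and the vertical path from $z_{t-1}$ to $z_{t+1}$. Let $P_t$ be its polygon, given by Lemma~\ref{lem:polygon}. We first make all the $P_t$ empty.

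A curve that enters $P_t$ must leave it again, so it has two neighbours on $F_t$. The only candidates are $z_{t-2}$, if $F_{t-1}$ is a triangle, and $z_{t+2}$, if $F_{t+1}$ is a triangle. By symmetry, we may suppose that $F_t$ is a triangle and that $z_{t-1}$ enters $P_{t+1}$. It cuts off a corner of $P_{t+1}$, and this corner is $P_t$. The triangle $P_t$ is empty, since neither $z_{t-2}$ nor $z_{t+2}$ can enter $P_{t+1}$.

If $F_{t-1}$ exists, we claim that $P_t$ is also a corner of $P_{t-1}$. Otherwise, $P_{t-1}$ and $P_t$ occupy opposite quadrants at $z_{t-1}\cap z_t$. From this point, follow $z_t$ away from $P_t$. We are then travelling along a side of $P_{t-1}$ and along a side of $P_{t+1}$. These sides end at the crossings of $z_t$ with its upper vertical neighbour $y$ and its lower vertical neighbour $y'$, respectively. Depending on which comes first, $y$ enters $P_{t+1}$ or $y'$ enters $P_{t-1}$. But $y$ has only one neighbour on $F_{t+1}$, and $y'$ has only one on $F_{t-1}$. This proves the claim.

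The triangle move across $P_t$ now removes $z_{t-1}$ from $P_{t+1}$, and $z_{t+1}$ from $P_{t-1}$. It does not make a curve enter any other polygon. After finitely many such moves, all the $P_t$ are empty.

Consecutive polygons then occupy opposite quadrants at their common corner. So the $P_t$ lie alternately to the left and to the right of their boundary curves. After reversing all curves if necessary, each lies on the same side as in the standard system. An empty polygon forces its two corners on a given curve to be consecutive crossings, in an order dictated by the side on which it lies. Thus, on every curve, the crossings that belong to faces form an interval, ordered as in the standard system.

If $m\geq4$, a curve that lies on a face has at most one further crossing, and every other curve has at most two crossings. So all cyclic orders are standard. A neighbourhood of the curves and the polygons is then the standard sum.

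If $m=3$, the only remaining freedom is the order of the two vertical neighbours of $z_2$. The same holds for $m=2$, after reversing all curves if necessary to adjust the cyclic order on $z_1$. In both cases, $z_2$ is the only curve of its column that crosses the rectangular patch. Regluing with a half-turn, and reversing all curves of that column, preserves all signs and exchanges the two orders. So one of the two gluings gives the required surface.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:real}}
The faces span the cycle space of $\Gamma(\beta)$. By Lemmas~\ref{lem:polygon} and~\ref{lem:layered}, the system $C$ is layered, and $L(C)$ is the binding of the open book whose monodromy is the product of the twists, column by column. We show that this open book is a variant of $\Sigma_\beta$.

Let $S'_i\subset\Sigma$ be a regular neighbourhood of the curves of column $i$. The groups $H_1(S'_i)$ form a direct sum decomposition of $H_1(\Sigma)$. Since $\Sigma$ is not closed, it follows that no boundary curve of an $S'_i$ bounds a disc, and that boundary curves from different columns are not isotopic. Isotope the $S'_i$ so that their boundaries are pairwise in minimal position. Then $S'_i$ and $S'_j$ are disjoint for $|i-j|\geq2$.

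In the embedding of Lemma~\ref{lem:two}, the multicurves $\partial S_i$ and $\partial S_{i+1}$ form no bigon. Indeed, the patch has at least four sides, and its sides are essential arcs in the summands that they cross. No boundary curve of the sum bounds a disc in $\Sigma$, by the same homological argument as before. Minimal position of two multicurves is unique up to ambient isotopy~\cite{FM}. Hence $S'_i\cap S'_{i+1}$ is a patch, glued as in Lemma~\ref{lem:two}.

The lemma, applied on either side of column $i$, gives two identifications of $S'_i$ with $S_i$. Both match the unoriented brick curves. By the Alexander method~\cite{FM}, they agree up to isotopy and $\iota_i$. So each of the two patches on $S_i$ is isotopic to its standard position or to the image of that position under $\iota_i$. In particular, each can be isotoped off the cocores of the bands. As the patches are disjoint, this can be done for both at once, which puts each into a Seifert disc. A patch with $k_i\geq3$ can lie in only one of the two discs. A rectangle may have slid across a band, but this amounts to applying $\iota_i$ and possibly a half-turn.

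The union of the $S'_i$ is therefore a variant of $\Sigma_\beta$. Its inclusion into $\Sigma$ is an isomorphism on homology, so its complement is a collar of $\partial\Sigma$. Lemma~\ref{lem:variant} completes the proof.\qed

\section{Proof of Theorem~\ref{thm:braid}}\label{sec:proof1}

Suppose first that the linking graphs are connected. The system $C(\beta)$ is layered and rigid, so it is totally coherent by Proposition~\ref{prop:coherent}. Apply to it a sequence of mutations that takes $\Gamma(\beta)$ to $\Gamma(\beta')$. Proposition~\ref{prop:link} yields a coherent, totally coherent system $C$ with quiver $\Gamma(\beta')$ and $L(C)=\widehat\beta$. By Proposition~\ref{prop:real}, this link is a positive mutant of $\widehat{\beta'}$.

In general, two adjacent columns with no arrow between them are summed along a bigon. So $\widehat\beta$ is a connected sum of positive braid links, one for each component of $\Gamma(\beta)$. Quiver mutation preserves components. The summands of $\widehat\beta$ and $\widehat{\beta'}$ are thus positive mutants in pairs.

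It does not matter along which components the sums are formed. To move a summand to another strand, bring the two strands side by side with parallel orientations, and rotate a ball containing both of them and the summand. This is a positive mutation. The first assertion of the theorem follows, and the second is a consequence of the next lemma.

\begin{lemma}\label{lem:conway}
Let $L$ be a prime non-split link without essential Conway spheres. Then every positive mutant of $L$ is isotopic to $L$ as an oriented link.
\end{lemma}

\begin{proof}
Consider one positive mutation. Its Conway sphere compresses on one side. We may assume that this is the side being rotated, since rotating the other side gives the same link. The tangle on this side is a rational tangle with a connected summand, possibly trivial, on each string. Let $L_0$ be the link obtained by removing these two summands.

Rational tangles are invariant under Conway mutation. So the mutant consists of the same oriented link $L_0$ and the same two oriented summands, possibly on exchanged strings. As $L$ is prime, at most one of these three links differs from the unknot. The mutant is therefore isotopic to $L$.
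\end{proof}

\section{Proof of Theorem~\ref{thm:sing}}\label{sec:proof2}

The real zero set of a real morsification is a \emph{divide} $D$, an immersed curve in a disc. The vertices of its quiver $Q(D)$ fall into three classes: the bounded regions of one sign, the nodes, and the bounded regions of the other sign. There is an arrow for each corner of a bounded region at a node, and for each edge between two bounded regions. Arrows lead from the first class to the second, from the second to the third, and from the third to the first. Multiple arrows are allowed. Changing the sign of the function reverses all arrows, so sign conventions play no role in Theorem~\ref{thm:sing}. We number the vertices class by class, and use the following known facts.

\begin{itemize}
\item[(D1)] The quiver $Q(D)$ is connected and plane, and its bounded regions are oriented triangles. Its standard system $C(D)$ is a distinguished system of vanishing cycles on the Milnor fibre~\cite{AC2,AC3,GZ}. In particular, $C(D)$ is layered, and $L(C(D))$ is the link of the singularity.
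\item[(D2)] Topologically equivalent plane curve singularities are joined by a family with constant Milnor number. Their distinguished systems are therefore related by Hurwitz moves, after an identification of the Milnor fibres~\cite{AGV,LR}.
\item[(D3)] Every topological type has a real form with a morsification whose divide is \emph{scannable}. This means that the divide consists of strands running from left to right, with some disjoint pairs of adjacent strands capped off at either end. Such divides come from Gusein-Zade's construction with Chebyshev polynomials; see~\cite{GZ,CP} and~\cite[Section~11]{FPST}.
\item[(D4)] The quiver of a scannable divide is mutation equivalent to the linking graph of a positive braid word~\cite[Sections~12 and~13]{FPST}.
\item[(D5)] The monodromy of a plane curve singularity has trace $1$ on the first homology of the Milnor fibre~\cite{AC1}.
\end{itemize}

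\begin{lemma}\label{lem:dividerigid}
The system $C(D)$ is rigid for the divide $D$ of any real morsification.
\end{lemma}

\begin{proof}
By (D2), (D3) and the invariance of rigidity under Hurwitz moves, we may assume that $D$ is scannable. Its bounded regions then lie in rows, and two of them share at most one edge.

A closed path of positive length in $Q(D)$ gives a closed walk through adjacent bounded regions. A step from the first class to the third passes through one of the two endpoints of the edge that it crosses. The relation belonging to that edge says that this choice is immaterial. So a trace is a function of the walk.

Let $Z,Z'$ be opposite quadrants at a node. Let $X,Y$ be bounded regions among the other two quadrants, possibly equal. The relations belonging to the arrows at this node say that the walks $(X,Z,Y)$ and $(X,Z',Y)$ are equal, where a walk through an unbounded region counts as zero.

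Given a closed walk, choose a region $Z$ on it whose right end is furthest to the left. Let $X$ and $Y$ be its predecessor and its successor. The right end of $Z$ is a node. Otherwise $X$ would also end in a cap, and adjacent rows are never both capped. The regions $X$ and $Y$ extend beyond this node, so they are quadrants at it.

We may therefore replace $Z$ by the opposite quadrant $Z'$, which lies further to the right. After finitely many such steps, the walk meets an unbounded region. Every trace thus vanishes on it, and Lemma~\ref{lem:trace} applies.
\end{proof}

The next lemma lets us avoid a direct analysis of the realisations of $Q(D)$. It is related to the uniqueness statements for graded potentials in~\cite{AO,Ca}.

\begin{lemma}\label{lem:transfer}
Let $D$ be the divide of a real morsification. Let $C$ be a coherent system with quiver $Q(D)$, obtained from a rigid layered system by iterated mutation and isotopy. Then $C$ is layered, and $\cA(C)\cong\cA(C(D))$, object by object.
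\end{lemma}

\begin{proof}
By Proposition~\ref{prop:coherent} and Lemma~\ref{lem:dividerigid}, both $W_3(C)$ and $W_3(C(D))$ have dense $G$-orbits in $U$. So they lie in the same orbit.

If $b_{ij}$ is the number of arrows $i\to j$, then $\dim G=\sum b_{ij}^2$. Likewise, $\dim U=\sum b_{ij}b_{jl}b_{li}$, summed over triples with $i$ in the first class. The monodromy of the singularity acts on homology as $(1+N_1)(1+N_2)(1+N_3)$. Here $N_a(x)=\sum(\gamma_i\cdot x)\gamma_i$, summed over the vanishing cycles of the $a$-th class. Its trace is $n-\dim G+\dim U$. By (D5), we get $\dim G-\dim U=n-1$.

The stabiliser of $W_3(C)$ thus has dimension $n-1$. It contains the torus $H$ whose elements multiply each $V_{ij}$ by $h_j/h_i$, for some $h\in(\K^\times)^n$. This torus also has dimension $n-1$, as $Q(D)$ is connected. So $H$ has finite index in the stabiliser.

Let $w$ be the weight function of $C$. By Lemma~\ref{lem:layered}(1), the one-parameter subgroup that multiplies each arrow $x$ by $t^{w(x)-w_0(x)}$ fixes $W_3(C)$. It must lie in $H$. Hence $w-w_0$ is a coboundary, and $C$ is layered.

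Finally, curves in the same class are disjoint, and there are only three classes. So $\cA(C)$ has no higher products. Its multiplication is given by $W_3(C)$, and the orbit of this element determines it up to isomorphism.
\end{proof}

\begin{lemma}\label{lem:algebraic}
The link of a plane curve singularity is non-split and prime, and has no essential Conway sphere.
\end{lemma}

\begin{proof}
This is clear for the Hopf link. In all other cases, the exterior is an irreducible graph manifold with a splice diagram whose weights are positive~\cite{EN}. Two regular fibres of one of its Seifert pieces have non-zero linking number, namely the product of the weights at the corresponding node. In particular, no fibre is a meridian of the link.

Suppose that the exterior contains an essential planar surface $P$ bounded by two or four meridians. Isotope $P$ to meet the decomposing tori minimally, so that its parts are horizontal or vertical in the Seifert pieces. Parts that contain a meridian are horizontal, and so meet every boundary torus of their piece. If $P$ missed the decomposing tori, then a Seifert fibration of $S^3$ would have a horizontal sphere, which is impossible.

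None of the Seifert pieces contains a horizontal annulus. So $P$ has four punctures, and consists of two twice-punctured discs, possibly with vertical annuli between them. The boundary $c$ of the first disc is an essential curve on a decomposing torus, and it bounds a disc in $S^3$ on one side of that torus. It cannot also bound a disc on the other side. So the next part of $P$ is a vertical annulus, and $c$ is a fibre. But two parallel copies of $c$ on the torus have linking number zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Let $D_1$ and $D_2$ be the two divides, and $L_1$ and $L_2$ the links of the singularities. By (D3), choose a scannable divide $D_3$ for the topological type of the second singularity. By (D4), choose a positive braid word $\beta$ with $\Gamma(\beta)$ mutation equivalent to $Q(D_3)$.

The system $C(D_1)$ is layered and rigid. By Propositions~\ref{prop:coherent} and~\ref{prop:link}, it can be mutated into a coherent system $C$ with quiver $Q(D_2)$ and link $L_1$. By Lemma~\ref{lem:transfer}, the system $C$ is layered, and $\cA(C)\cong\cA(C(D_2))$.

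By (D2), some sequence of Hurwitz moves takes $C(D_2)$ to $C(D_3)$. Apply the same moves to $C$, and put the resulting system $C'$ into minimal position. By (F4), suitable gradings give $\cA(C')\cong\cA(C(D_3))$, object by object. In particular, $C'$ is rigid. By (F1), the numbers and degrees of its crossings are those of $C(D_3)$. So $C'$ is coherent and layered, with quiver $Q(D_3)$. Hurwitz moves preserve the product of the twists, so $L(C')=L_1$ by Lemma~\ref{lem:layered}.

We now have two rigid layered systems with quiver $Q(D_3)$. They are $C'$, with link $L_1$, and $C(D_3)$, with link $L_2$. Mutate both into systems with quiver $\Gamma(\beta)$. By Propositions~\ref{prop:coherent}, \ref{prop:link} and~\ref{prop:real}, both $L_1$ and $L_2$ are positive mutants of $\widehat\beta$. By Lemmas~\ref{lem:algebraic} and~\ref{lem:conway}, they are isotopic. The singularities therefore have the same topological type.
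\end{proof}

\section{Perspectives}

The main question left open is whether the mutation class of the linking graph is a link invariant.

\begin{problem}
Do non-split positive braid words whose closures are positive mutants have mutation equivalent linking graphs?
\end{problem}

For morsifications, the corresponding statement is the other half of the conjecture in~\cite{FPST}. By (D2) and Lemma~\ref{lem:dividerigid}, it would follow from a positive answer to the next question.

\begin{problem}
If two rigid layered systems are related by Hurwitz moves, are their quivers mutation equivalent?
\end{problem}

Theorem~\ref{thm:braid} does not extend to arbitrary plabic graphs. Casals has found such graphs with mutation equivalent quivers and different HOMFLY polynomials~\cite{Ca}. Rigidity seems to be the natural hypothesis for an extension.

\begin{problem}
Which checkerboard graphs in the sense of~\cite{BLL} have rigid standard systems? If two rigid layered systems have mutation equivalent quivers, are their links positive mutants?
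\end{problem}

\begin{thebibliography}{99}

\bibitem{AC1} N.~A'Campo: \emph{Le nombre de Lefschetz d'une monodromie}, Indag.\ Math.~\textbf{35} (1973), 113--118.

\bibitem{AC2} N.~A'Campo: \emph{Le groupe de monodromie du d\'eploiement des singularit\'es isol\'ees de courbes planes I}, Math.\ Ann.~\textbf{213} (1975), 1--32.

\bibitem{AC3} N.~A'Campo: \emph{Real deformations and complex topology of plane curve singularities}, Ann.\ Fac.\ Sci.\ Toulouse Math.~\textbf{8} (1999), 5--23.

\bibitem{AO} C.~Amiot, S.~Oppermann: \emph{Cluster equivalence and graded derived equivalence}, Doc.\ Math.~\textbf{19} (2014), 1155--1206.

\bibitem{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko: \emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.

\bibitem{BLL} S.~Baader, L.~Lewark, L.~Liechti: \emph{Checkerboard graph monodromies}, Enseign.\ Math.~\textbf{64} (2018), 65--88.

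\bibitem{BK} L.~Balke, R.~Kaenders: \emph{On a certain type of Coxeter--Dynkin diagrams of plane curve singularities}, Topology~\textbf{35} (1996), 39--54.

\bibitem{BIRS} A.~B.~Buan, O.~Iyama, I.~Reiten, D.~Smith: \emph{Mutation of cluster-tilting objects and potentials}, Amer.\ J.\ Math.~\textbf{133} (2011), 835--887.

\bibitem{Ca} R.~Casals: \emph{Monodromy of plane curve singularities and quiver mutation}, arXiv:2608.12484.

\bibitem{CG} R.~Casals, H.~Gao: \emph{A Lagrangian filling for every cluster seed}, Invent.\ Math.~\textbf{237} (2024), 809--868.

\bibitem{CP} O.~Couture, B.~Perron: \emph{Representative braids for links associated to plane immersed curves}, J.~Knot Theory Ramifications~\textbf{9} (2000), 1--30.

\bibitem{DWZ} H.~Derksen, J.~Weyman, A.~Zelevinsky: \emph{Quivers with potentials and their representations I: Mutations}, Selecta Math.~\textbf{14} (2008), 59--119.

\bibitem{EN} D.~Eisenbud, W.~Neumann: \emph{Three-dimensional link theory and invariants of plane curve singularities}, Annals of Mathematics Studies~110, Princeton University Press, 1985.

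\bibitem{FM} B.~Farb, D.~Margalit: \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FPST} S.~Fomin, P.~Pylyavskyy, E.~Shustin, D.~Thurston: \emph{Morsifications and mutations}, J.~Lond.\ Math.\ Soc.~\textbf{105} (2022), 2478--2567.

\bibitem{Ga} D.~Gabai: \emph{The Murasugi sum is a natural geometric operation}, Contemp.\ Math.~\textbf{20} (1983), 131--143.

\bibitem{GL} P.~Galashin, T.~Lam: \emph{Plabic links, quivers, and skein relations}, arXiv:2208.01175.

\bibitem{GS} M.~de Graaf, A.~Schrijver: \emph{Making curves minimally crossing by Reidemeister moves}, J.~Combin.\ Theory Ser.~B~\textbf{70} (1997), 134--156.

\bibitem{GZ} S.~M.~Gusein-Zade: \emph{Dynkin diagrams for singularities of functions of two variables}, Funct.\ Anal.\ Appl.~\textbf{8} (1974), 295--300.

\bibitem{KY} B.~Keller, D.~Yang: \emph{Derived equivalences from mutations of quivers with potential}, Adv.\ Math.~\textbf{226} (2011), 2118--2168.

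\bibitem{Kr} D.~Krcatovich: \emph{The reduced knot Floer complex}, Topology Appl.~\textbf{194} (2015), 171--201.

\bibitem{LR} L\^e D.~T., C.~P.~Ramanujam: \emph{The invariance of Milnor's number implies the invariance of the topological type}, Amer.\ J.\ Math.~\textbf{98} (1976), 67--78.

\bibitem{LS} P.~Leviant, E.~Shustin: \emph{Morsifications of real plane curve singularities}, J.~Singul.~\textbf{18} (2018), 307--328.

\bibitem{LMZ} T.~Lidman, A.~H.~Moore, C.~Zibrowius: \emph{L-space knots have no essential Conway spheres}, Geom.\ Topol.~\textbf{26} (2022), 2065--2102.

\bibitem{Se1} P.~Seidel: \emph{Vanishing cycles and mutation}, European Congress of Mathematics, Vol.~II (Barcelona, 2000), Progr.\ Math.~202, Birkh\"auser, 2001, 65--85.

\bibitem{Se2} P.~Seidel: \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{Se3} P.~Seidel: \emph{Suspending Lefschetz fibrations, with an application to local mirror symmetry}, Comm.\ Math.\ Phys.~\textbf{297} (2010), 515--528.

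\bibitem{STW} V.~Shende, D.~Treumann, H.~Williams: \emph{On the combinatorics of exact Lagrangian surfaces}, arXiv:1603.07449.

\bibitem{Sta} J.~R.~Stallings: \emph{Constructions of fibred knots and links}, Proc.\ Sympos.\ Pure Math.~XXXII, Part~2, Amer.\ Math.\ Soc., 1978, 55--60.

\end{thebibliography}
\end{document}
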